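\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[left=1in,top=1in,right=1in]{geometry}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\counterwithin{equation}{section}

\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\rk}{\operatorname{rk}}

\title{On the Eckhoff--Linhart--Welzl conjecture\\ for sublevels of spherical arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Eckhoff, Linhart, and Welzl conjectured that, for $k\leq (n-d-2)/2$, no simple arrangement of $n$ hemispheres in $\mathbb{S}^d$ has more vertices of level at most $k$ than the cyclic arrangement. Wagner proved this up to a factor of $4$. For all $k\geq d$ in this range, we prove it up to the factor
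\[ \left(\frac{k+d}{k-d+2}\right)^{d}, \]
which tends to $1$ whenever $k/d^2\to\infty$. In every fixed dimension, this determines asymptotically the maximum numbers of $(\leq k)$-facets and of $(\leq k)$-sets, for all large $k$ up to the middle level.
\end{abstract}

\section{Introduction}

Let $d\geq1$, and let $V=(v_1,\dots,v_n)$ consist of $n\geq d+2$ vectors of $\mathbb{R}^{d+1}$ in \textit{general position}, so that any $d+1$ of them form a basis. The great spheres $v_i^\perp$ cut $\mathbb{S}^d$ into faces. The \textit{level} of a face is the number of indices $i$ with $\langle v_i,x\rangle<0$ for $x$ in that face. We write $f_{s,\leq k}(V)$ for the number of faces of level at most $k$ that lie on exactly $s$ of the great spheres, and $N_k(V)=f_{d,\leq k}(V)$ for the number of such vertices. If $v_i=(1,p_i)$ for points $p_i\in\mathbb{R}^d$, then $N_k(V)$ counts the $(\leq k)$-facets of the point set and $f_{0,\leq k}(V)$ counts its $(\leq k)$-sets.

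The \textit{cyclic configuration} $\Cyc_n$ is given by $v_i=(1,i,\dots,i^d)$. Eckhoff~\cite{Eck}, Linhart~\cite{Lin}, and Welzl~\cite{Wel} proposed versions of the following conjecture, which we state as in~\cite{SW}:
\begin{equation}\label{elw}
    f_{s,\leq k}(V)\leq f_{s,\leq k}(\Cyc_n) \quad\text{for } 0\leq s\leq d \text{ and } 0\leq k\leq \frac{n-d-2}{2}.
\end{equation}
The case $k=0$ is McMullen's Upper Bound Theorem~\cite{McM70}. For vertices, \eqref{elw} is known when $d\leq2$~\cite{AG,Peck}, for point sets in $\mathbb{R}^3$~\cite{Wel}, and for arrangements of affine halfspaces with $d\leq4$~\cite{Lin}. Streltsova and Wagner~\cite{SW} settled the case $n=d+4$. In general, Clarkson and Shor~\cite{CS} found the right order of magnitude for fixed $d$, and Wagner~\cite{Wag} proved $N_k(V)\leq4N_k(\Cyc_n)$.

The conjecture can also be read as saying that circuits tend to be balanced. Gale duality turns the antipodal pairs of vertices of $V$ into the circuits of a configuration of rank $n-d-1$. Then $N_k(V)$ counts the circuits of \textit{type} at most $k$, meaning that one of the two signs occurs at most $k$ times. For rank three and $k=1$, the resulting inequality is Hill's bound on the number of balanced quadruples, which Zeng~\cite{Zeng} extended to oriented matroids. Hill's conjecture has since been proved~\cite{OAI} (see also~\cite{Bal,SS}), while \eqref{elw} has remained open~\cite{HNS}.

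We prove that \eqref{elw} holds asymptotically, in every dimension and over the whole range of levels. Let $\Phi_d(x)$ be the probability that heads win a majority vote among $d$ independent coins, each showing heads with probability $x$, where a tie is broken by a fair coin.

\begin{theorem}\label{main}
Let $V$ consist of $n$ vectors in general position in $\mathbb{R}^{d+1}$, and let $0\leq k\leq (n-d-2)/2$. Then
\[ N_k(V)\leq \frac{2n^d}{d!}\,\Phi_d\!\left(\frac{k+d}{n}\right). \]
If moreover $k\geq d$, then
\[ N_k(V)\leq\left(\frac{k+d}{k-d+2}\right)^{d} N_k(\Cyc_n). \]
\end{theorem}

\begin{corollary}\label{faces}
For every $d$ there is a constant $c_d$ such that $f_{s,\leq k}(V)\leq(1+c_d/k)\,f_{s,\leq k}(\Cyc_n)$ whenever $0\leq s\leq d$ and $c_d\leq k\leq(n-d-2)/2$.
\end{corollary}

Since $\Cyc_n$ comes from a point set, both results are asymptotically sharp already for points in $\mathbb{R}^d$. We do not obtain the exact inequality \eqref{elw}. Our proof also uses a motion of vectors, so it does not apply to non-realizable oriented matroids.

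We move $\Cyc_n$ to $V$ and express $N_k(\Cyc_n)-N_k(V)$ as a signed count of flips, following Streltsova and Wagner~\cite{SW,SW2}. We then approximate the partial sums of these differences by ranks of bilinear forms, and prove that the ranks increase. Following a pairing through flips goes back to McMullen~\cite{McM93}, and the link between levels and the $g$-theorem appears in~\cite{Wel}. Differentiating squares in characteristic two is an idea of Papadakis and Petrotou~\cite{PP}, developed in~\cite{APP,KX,Oba} and used for crossing numbers in~\cite{SS}. Our Claim~\ref{square} is a Gale dual form of an identity of this kind proved by Karu and Xiao~\cite{KX}. The new ingredients are a random two-coloring of the vectors, a degenerate choice of linear forms that discards the circuits of large type, and a product with a large cube that makes the characteristic-two argument available away from the middle level.

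\section{Preliminaries}

Throughout, we put $r=d+1$. A vertex of $\Cyc_n$ corresponds to a polynomial $\pm\prod_{i\in D}(t-i)$ with $D\in\binom{[n]}{d}$. The roots split $[n]\setminus D$ into $r$ possibly empty intervals of alternating signs. The number $j$ of negative intervals is $\lfloor r/2\rfloor$ for one choice of the sign and $\lceil r/2\rceil$ for the other. If we move the negative intervals to the front, the vertices of level at most $k$ become the $d$-sets whose $j$-th smallest element is at most $k+j$. Hence
\begin{equation}\label{cyclic}
    N_k(\Cyc_n)=\sum_{j}\sum_{i=j}^{d}\binom{k+j}{i}\binom{n-k-j}{d-i}, \qquad\text{while}\qquad 2\Phi_d(x)=\sum_{j}\sum_{i=j}^{d}\binom{d}{i}x^i(1-x)^{d-i}.
\end{equation}
In both formulas, the outer sum has the two terms $j=\lfloor r/2\rfloor$ and $j=\lceil r/2\rceil$, even if they coincide.

Next, we move a small generic perturbation of $\Cyc_n$ to $V$ along a straight segment in $\mathbb{R}^{r\times n}$. The $r\times r$ minors are distinct irreducible polynomials of degree $r$. So general position fails at no more than $r\binom nr\leq n^r$ moments, and at each of them exactly one minor vanishes and changes sign. These moments are called \textit{flips}.

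At a flip, the vectors indexed by some $r$-set $C$ span a hyperplane $H$ that contains no other vector of the configuration. They have a linear dependence with no zero coefficient. We write $C=A\cup B$ for its positive and negative parts, choosing the overall sign so that $|A|\geq|B|$.

\begin{lemma}\label{flip}
The two sides of $H$ split $[n]\setminus C$ into sets $S$ and $T$ with the following properties.
\begin{enumerate}
    \item For $e\notin C$, the dependence on $C\cup\{e\}$ can be scaled to be positive on $A$ and negative on $B$, both just before and just after the flip. Just before, it is positive at $e$ if and only if $e\in S$. Just after, it is positive at $e$ if and only if $e\in T$.
    \item The dependence on any other $(r+1)$-set has the same nonzero signs before, at, and after the flip.
\end{enumerate}
Moreover, writing $[\,\cdot\,]$ for an indicator, we have
\begin{equation}\label{deficit}
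    N_k(\Cyc_n)-N_k(V)=\sum_{\text{flips}}(r-2|B|)\big([\,|S|=k\,]-[\,|T|=k\,]\big).
\end{equation}
\end{lemma}

This is the description of mutations in~\cite{SW2}, and we recall the argument. The coefficients of the dependence on an $(r+1)$-set are its signed minors, which gives the second property. For $C\cup\{e\}$, the coefficient of $v_e$ is the minor of $C$, which changes sign. At the flip, the other coefficients form a fixed dependence on $C$ multiplied by $\varphi(v_e)$, where $\varphi$ is a linear functional with kernel $H$. This gives the first property.

Only the vertices determined by subsets of $C$ change their levels. For $i\in C$, consider the functional that vanishes on $C\setminus\{i\}$, is positive on $T$, and is negative on $S$. Applying it to a dependence from the first property shows that it is negative at $v_i$ exactly when $i\in B$ before the flip, and exactly when $i\in A$ after it. So the number of these vertices at level $|S|$ drops from $|A|$ to $|B|$, and the others have level $|S|+1$. Likewise, the number of their antipodes at level $|T|$ rises from $|B|$ to $|A|$, and the others have level $|T|+1$. This proves \eqref{deficit}.

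We also need a fact from linear algebra.

\begin{lemma}\label{update}
Let $\beta$ be a bilinear form on a product $\mathcal{U}\times\mathcal{W}$ of finite-dimensional spaces over a field $\FF$. Given linear maps $\phi:\mathcal{U}\to\FF^M$ and $\psi:\mathcal{W}\to\FF^M$ and nonzero scalars $\omega_1,\dots,\omega_M$, put
\[ \beta'(F,G)=\beta(F,G)+\sum_{i=1}^M\omega_i\,\phi_i(F)\psi_i(G). \]
Then $|\rk\beta'-\rk\beta|\leq M$. If $\psi$ maps the right kernel of $\beta$ onto $\FF^M$, then $\rk\beta'\geq\rk\beta$. If in addition $\phi$ maps the left kernel of $\beta$ onto $\FF^M$, then $\rk\beta'=\rk\beta+M$.
\end{lemma}

The first assertion is clear. Under the hypothesis on $\psi$, testing against the right kernel of $\beta$ shows that $\phi$ vanishes on the left kernel of $\beta'$. Hence the left kernel of $\beta'$ is the intersection of $\ker\phi$ with the left kernel of $\beta$, and the other two assertions follow.

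\section{Proof}

\subsection{Reduction to a limit}

For $k\geq d$ and $1\leq j\leq i\leq d$, we have
\[ \binom{k+j}{i}\geq\frac{(k-d+2)^i}{i!} \quad\text{and}\quad \binom{n-k-j}{d-i}\geq\frac{(n-k-d)^{d-i}}{(d-i)!}. \]
So the second inequality of Theorem~\ref{main} follows from the first by comparing the sums in \eqref{cyclic} term by term. We derive the first inequality from an asymptotic statement.

\begin{claim}\label{limit}
Fix $d$ and $0<x<1/2$. Along any sequence of configurations $V$ in general position in $\mathbb{R}^{d+1}$ whose sizes $n$ tend to infinity, $N_{\lfloor xn\rfloor}(V)\leq (2\Phi_d(x)/d!+o(1))\,n^d$.
\end{claim}

Assume this claim, and let $V$ and $k$ be as in Theorem~\ref{main}. Antipodal vertices have levels adding up to $n-d>2k$, so $N_k(V)\leq\binom nd$. This suffices when $k+d\geq n/2$, because $\Phi_d$ is increasing and $\Phi_d(1/2)=1/2$. Otherwise, replace each $v_i$ by $w$ vectors very close to it, keeping general position. Every vertex of level at most $k$ gives rise to $w^d$ vertices of level at most $w(k+d)$. We apply Claim~\ref{limit} with $x=(k+d)/n$ and $w\to\infty$, and divide by $w^d$. This gives the theorem.

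It remains to prove Claim~\ref{limit}. From now on, $d$ is fixed and $n\to\infty$. We pass to a subsequence along which $N_{\lfloor xn\rfloor}(V)/n^d$ tends to its upper limit. For each $0\leq b<r/2$, we place a mass $n^{-r}$ at $|S|/n$ for every flip with $|B|=b$. This gives a measure on $[0,1]$ of total mass at most $1$. After passing to a further subsequence, these measures converge weakly to measures $\nu_b$. Call $\kappa\in(0,1/2)$ \textit{regular} if neither $\kappa$ nor $1-\kappa$ is an atom of any $\nu_b$. All but countably many $\kappa$ are regular. Put
\[ \gamma_b(\kappa)=\nu_b([0,\kappa])-\nu_b([1-\kappa,1]). \]
For regular $\kappa$, equation \eqref{deficit} gives
\begin{equation}\label{cumulative}
    n^{-r}\sum_{k\leq\kappa n}\big(N_k(\Cyc_n)-N_k(V)\big)\longrightarrow\sum_{b<r/2}(r-2b)\,\gamma_b(\kappa).
\end{equation}

\begin{claim}\label{monotone}
For every integer $0\leq K\leq(r-1)/2$ and every $0<\rho<1/2$, the function
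\[ \Gamma(\kappa)=\sum_{b=0}^{K}(K+1-b)\,\rho^b(1-\rho)^{r-b}\,\gamma_b(\kappa) \]
is nondecreasing on the regular values of $\kappa$.
\end{claim}

To deduce Claim~\ref{limit}, let $\rho\to1/2$, and add the statements for $K=\lfloor(r-1)/2\rfloor$ and $K=\lfloor(r-2)/2\rfloor$. The two coefficients of $\gamma_b$ add up to $2^{-r}(r-2b)$, so the right side of \eqref{cumulative} is nondecreasing. For regular $\kappa$ and $\kappa'$ with $x<\kappa<\kappa'$, we obtain
\[ \sum_{\kappa n<k\leq\kappa'n}N_k(V)\leq\sum_{\kappa n<k\leq\kappa'n}N_k(\Cyc_n)+o(n^{d+1}). \]
Since $N_k$ is nondecreasing in $k$, it follows from \eqref{cyclic} that
\[ N_{\lfloor xn\rfloor}(V)\leq N_{\lfloor\kappa'n\rfloor}(\Cyc_n)+o(n^d)=(2\Phi_d(\kappa')/d!+o(1))\,n^d. \]
Letting $\kappa'$ decrease to $x$ proves Claim~\ref{limit}. We now turn to Claim~\ref{monotone}, starting with two subsections of pure algebra.

\subsection{A functional on polynomials}\label{functional}

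Let $I$ be a finite set whose elements are colored red or blue. Let $0\leq p<q<|I|$ be integers, and suppose there are at least $p$ blue elements. We put
\[ R=|I|-q-1 \quad\text{and}\quad \Omega=|\{e\in I:~e\text{ is blue}\}|-p. \]
A subset of $I$ is \textit{light} if it has at most $p$ blue elements. A \textit{cell} is a light $q$-set.

Take variables $z_0,\dots,z_q$, and call $z_0,\dots,z_p$ blue. To each $e\in I$ we attach the linear form
\[ L_e=\sum_{\alpha=0}^{q}t_{e\alpha}z_\alpha \quad\text{if $e$ is red}, \qquad L_e=\sum_{\alpha=0}^{p}t_{e\alpha}z_\alpha \quad\text{if $e$ is blue}. \]
The coefficients $t_{e\alpha}$ are independent indeterminates, and we work over the field $\FF=\FF_2(t_{e\alpha})$. Any $q+1$ or fewer of these forms are linearly independent, provided that at most $p+1$ of them are blue. For $W\subset I$, we write $L_W=\prod_{e\in W}L_e$. Let $\PP(a,m)$ be the space of homogeneous polynomials of degree $a$ in which every monomial has degree at least $m$ in the blue variables.

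For a cell $C$, define $\pi_C\in\FF^{q+1}$ by requiring
\[ L(\pi_C)=\det\big(L,(L_e)_{e\in C}\big) \]
for every linear form $L$. Signs play no role in characteristic two. We have $L_e(\pi_C)=0$ exactly when $e\in C$, and also $z_0(\pi_C)\neq0$. Given a function $\theta$ from the cells to $\FF_2$, we define
\[ \Lambda(P)=\sum_{C}\theta(C)\,\omega_C\,P(\pi_C), \qquad\text{where}\quad \omega_C=\prod_{e\in I\setminus C}\frac{1}{L_e(\pi_C)}. \]

\begin{claim}\label{vanish}
Let $W\subset I$, and suppose that $\sum_{e\in D}\theta(D\setminus\{e\})=0$ for every light $(q+1)$-set $D$ disjoint from $W$. Then $\Lambda(P)=0$ for every $P\in\PP(R,\Omega)$ divisible by $L_W$.
\end{claim}

We first show that every light $(q-1)$-set $E$ satisfies
\begin{equation}\label{line}
    \sum_{\text{cells }C\supset E}\omega_C\,P(\pi_C)=0.
\end{equation}
Restrict all polynomials to the two-dimensional space on which $L_e=0$ for all $e\in E$. In suitable coordinates on this space, $L_f(\pi_{E\cup\{e\}})$ is the $2\times2$ determinant of $L_e$ and $L_f$. Suppose the forms indexed by a set $J\subset I\setminus E$ are pairwise non-proportional there. For every binary form $Q$ of degree $|J|-2$, Lagrange interpolation gives
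\[ \sum_{e\in J}\frac{Q(\pi_{E\cup\{e\}})}{\prod_{f\in J\setminus\{e\}}L_f(\pi_{E\cup\{e\}})}=0. \]
If $E$ has fewer than $p$ blue elements, this is \eqref{line} with $J=I\setminus E$ and $Q=P$. If $E$ has exactly $p$ blue elements, then all blue variables restrict to multiples of a single linear form. So the product of the $\Omega$ blue forms outside $E$ divides the restriction of $P$. We let $Q$ be the quotient and $J$ be the set of red elements outside $E$, and again obtain \eqref{line}.

Now, $P(\pi_C)=0$ whenever $C$ meets $W$. Every cell has a red element, so we may assume that there is a red element $g\notin W$. For a cell $C$ disjoint from $W$, we have
\[ \theta(C)=\sum_{E}\theta(E\cup\{g\}), \]
where $E$ runs over the $(q-1)$-subsets of $C\setminus\{g\}$. This is trivial if $g\in C$, and otherwise it is our hypothesis for $D=C\cup\{g\}$. Substituting it into $\Lambda(P)$ and exchanging the sums expresses $\Lambda(P)$ as a combination of the sums \eqref{line}. This proves Claim~\ref{vanish}.

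\subsection{The square identity}

In this subsection, $\theta$ is arbitrary.

\begin{claim}\label{square}
Let $G$ and $h$ be monomials, and let $\alpha:I\to\{0,\dots,q\}$ satisfy $\alpha(e)\leq p$ for all blue $e$. Suppose that
\[ h\prod_{e\in I}z_{\alpha(e)}=G^2z_0z_1\cdots z_q. \]
Then the operator $\partial=\prod_{e\in I}\partial/\partial t_{e\alpha(e)}$ satisfies $\partial\Lambda(F^2h)=\Lambda(FG)^2$ for every $F\in\FF[z_0,\dots,z_q]$.
\end{claim}

Every derivation of $\FF$ annihilates squares, and $\theta(C)^2=\theta(C)$. So it suffices to prove, for each cell $C$, that
\[ \partial\big(\omega_C\,h(\pi_C)\big)=\omega_C^2\,G(\pi_C)^2. \]
Write $M_e=z_{\alpha(e)}$. The point $\pi_C$ depends only on the coefficients of the forms indexed by $C$. Hence the derivatives with $e\notin C$ turn $\omega_Ch(\pi_C)$ into $\omega_C^2P_0(\pi_C)$, where $P_0=h\prod_{e\notin C}M_e$ has the odd degree $2\deg G+1$. We must show that the derivatives with $e\in C$ turn $P_0(\pi_C)$ into $G(\pi_C)^2$.

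We adjoin commuting elements $\varepsilon_e$ with $\varepsilon_e^2=0$ for $e\in C$. Let $\pi'$ be defined like $\pi_C$, but from the forms $L_e+\varepsilon_eM_e$. The derivative we want is the coefficient of $\prod_{e\in C}\varepsilon_e$ in $P_0(\pi')$. Choose a linear form $L_*$ with $L_*(\pi_C)=1$. Then $L_*$ and $(L_e)_{e\in C}$ form a basis of determinant $1$. By setting $L_*=1$, we regard polynomials as polynomials in the variables $L_e$, $e\in C$. For $U\subset C$, let $\langle L_U\rangle P$ denote the coefficient of the monomial $L_U$ in $P$. As in Good's form of Lagrange inversion~\cite{Good}, we consider the functional
\[ \Psi(P)=\sum_{U\subset C}\Big(\prod_{e\in U}\varepsilon_e\Big)\,\langle L_U\rangle\Big(P\prod_{e\in U}M_e\Big). \]
The definition and $\varepsilon_e^2=0$ give $\Psi(L_eP)=\varepsilon_e\Psi(M_eP)$. So $\Psi$ vanishes on the ideal generated by the forms $L_e+\varepsilon_eM_e$. This is the ideal of the point $\pi'/\Delta$, where $\Delta=L_*(\pi')$. Therefore $\Psi(P)=P(\pi'/\Delta)\,\Psi(1)$.

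Let $\mu_{ef}$ be the coefficient of $L_f$ in $M_e$. Then $\Delta=\det(\delta_{ef}+\varepsilon_e\mu_{ef})_{e,f\in C}$, while $\Psi(1)$ is the permanent of the same matrix. In characteristic two, this gives $\Psi(1)=\Delta$, and also $\Delta^2=1$. As $P_0$ is homogeneous of odd degree, we conclude that $\Psi(P_0)=P_0(\pi')$. The derivative we want is therefore
\[ \langle L_C\rangle\Big(P_0\prod_{e\in C}M_e\Big)=\langle L_C\rangle\big(G^2z_0\cdots z_q\big)=G(\pi_C)^2\cdot\langle L_C\rangle(z_0\cdots z_q). \]
Here we used that $G^2$ is a polynomial in the squares $L_e^2$ with constant term $G(\pi_C)^2$. The last factor is the permanent of the matrix expressing $z_0,\dots,z_q$ in our basis. It equals the determinant of that matrix, which is $1$. This proves Claim~\ref{square}.

\begin{claim}\label{lefschetz}
Let $F\in\PP(a,m)$, where $0\leq\Omega-2m\leq R-1-2a$. If $\Lambda(z_0FG)=0$ for all $G\in\PP(R-1-a,\Omega-m)$, then $\Lambda(FG)=0$ for all $G\in\PP(R-a,\Omega-m)$.
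\end{claim}

Indeed, let $G\in\PP(R-a,\Omega-m)$ be a monomial. The monomial $G^2z_1\cdots z_q$ has degree $|I|+(R-1-2a)$. Its degree in the blue variables is at least $(\Omega+p)+(\Omega-2m)$, and $\Omega+p$ is the number of blue elements of $I$. By the assumed inequalities, we can write
\[ G^2z_1\cdots z_q=h'\prod_{e\in I}z_{\alpha(e)}, \]
where $\alpha(e)\leq p$ for all blue $e$, and $h'$ is a monomial in $\PP(R-1-2a,\Omega-2m)$. Since $Fh'\in\PP(R-1-a,\Omega-m)$, the hypothesis gives $\Lambda(F^2z_0h')=0$. Claim~\ref{square} with $h=z_0h'$ now yields $\Lambda(FG)=0$.

\subsection{Colored circuits and a cube}

We return to the motion from $\Cyc_n$ to $V$, and fix $K\leq(r-1)/2$. Color $[n]=X\cup Y$, with $X$ red and $Y$ blue. A flip is \textit{matched} if $A\subset X$, $B\subset Y$, and $|B|\leq K$. At a given moment between flips, an $(r+1)$-set $D$ is \textit{matched} if $|D\cap Y|\leq K$ and its dependence can be scaled to be positive on $D\cap X$ and negative on $D\cap Y$. For an $r$-set $C$, let $\theta_0(C)\in\FF_2$ be the parity of the number of matched flips with $A\cup B=C$ that have occurred so far. For every $(r+1)$-set $D$ with $|D\cap Y|\leq K$, we have
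\begin{equation}\label{coboundary}
    \sum_{e\in D}\theta_0(D\setminus\{e\})=[\,D\text{ is matched}\,] \quad\text{in }\FF_2.
\end{equation}
Initially both sides vanish, because the dependences of $\Cyc_n$ alternate in sign, so each sign occurs more than $K$ times. By Lemma~\ref{flip} and $K<r/2$, each side changes exactly at the matched flips with $C\subset D$.

Let $\ell\geq K$ be an integer. We apply Section~\ref{functional} to
\[ I=[n]\cup\{x_1,\dots,x_{2\ell}\}\cup\{y_1,\dots,y_{2\ell}\}, \qquad q=r+2\ell, \qquad p=K+\ell, \]
where the new elements $x_i$ are red and the new elements $y_i$ are blue. Thus
\[ R=n+2\ell-r-1 \quad\text{and}\quad \Omega=|Y|+\ell-K. \]
For $J\subset[2\ell]$, put $x(J)=\{x_i:i\in J\}$ and $Q_J=\{y_i:i\in J\}\cup\{x_i:i\notin J\}$. We think of the sets $Q_J$ as the vertices of a cube. On the cells of the form $C\cup Q_J$ with $C\in\binom{[n]}{r}$ and $|J|\geq\ell$, we set $\theta(C\cup Q_J)=\theta_0(C)$. On all other cells, we set $\theta=0$. This defines a functional $\Lambda$ at every moment between flips, and initially $\Lambda=0$.

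Call $W\subset[n]$ \textit{blocking} at a given moment if it meets every matched $(r+1)$-set.

\begin{claim}\label{block}
If $W$ is blocking and $|J_0|=\ell$, then $\Lambda(P)=0$ for every $P\in\PP(R,\Omega)$ divisible by $L_WL_{x(J_0)}$.
\end{claim}

We check the hypothesis of Claim~\ref{vanish} for $W\cup x(J_0)$. Consider a light $(q+1)$-set that avoids $W\cup x(J_0)$ and contains a cell of the form $C\cup Q_J$. Then $J\supset J_0$, and there are two cases. If the remaining element lies in $[n]$, the set is $D\cup Q_J$, where $|D\cap Y|\leq K$ and $D\cap W=\emptyset$. The sum in Claim~\ref{vanish} is then the left side of \eqref{coboundary}, which is zero. Otherwise, the set contains both $x_i$ and $y_i$ for exactly one $i$. Only the two cells obtained by deleting $x_i$ or $y_i$ can contribute, and both have the value $\theta_0(C)$. This proves the claim.

\begin{claim}\label{sides}
For a matched flip, $W_S=(S\cap X)\cup(T\cap Y)$ is blocking just before the flip, and $W_T=(T\cap X)\cup(S\cap Y)$ is blocking just after it.
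\end{claim}

Suppose $D$ is matched just before the flip. If $D=C\cup\{e\}$, then $e\in W_S$ by the first property in Lemma~\ref{flip}. Otherwise, the dependence on $D$ keeps its signs at the moment of the flip. At that moment, take a linear functional that vanishes on $C$, is positive on $T$, and is negative on $S$. If $D$ avoided $W_S$, then applying this functional to the dependence would give a strictly positive sum, which is impossible. The argument for $W_T$ is the same.

\subsection{The rank at a flip}

For integers $a\geq m\geq0$, define
\[ \mathcal{U}(a,m)=\sum_{|J_0|=\ell}L_{x(J_0)}\,\PP(a,m) \quad\text{and}\quad \mathcal{W}(a,m)=\PP(R-\ell-a,\Omega-m). \]
Note that $\mathcal{U}(a,m)\subset\PP(a+\ell,m)$, and that products of elements of the two spaces lie in $\PP(R,\Omega)$. Let $\rk(a,m)$ be the rank of the bilinear form $(F,G)\mapsto\Lambda(FG)$ on $\mathcal{U}(a,m)\times\mathcal{W}(a,m)$.

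\begin{claim}\label{step}
If $2m\leq|Y|+\ell-K$ and $2(a-m)\leq|X|-\ell+K-r-2$, then $\rk(a,m)\leq\rk(a+1,m)$. If also $m\geq1$, then $\rk(a,m)\leq\rk(a,m-1)$.
\end{claim}

The two conditions say that $0\leq\Omega-2m\leq R-1-2(a+\ell)$. Map $\mathcal{U}(a,m)$ into $\mathcal{U}(a+1,m)$ by $F\mapsto z_0F$, and into $\mathcal{U}(a,m-1)$ by $F\mapsto F$. If either image of $F$ lies in the left kernel of the corresponding form, then $\Lambda(z_0FG)=0$ for all $G\in\PP(R-1-\ell-a,\Omega-m)$. By Claim~\ref{lefschetz}, $F$ then lies in the left kernel of the form on $\mathcal{U}(a,m)\times\mathcal{W}(a,m)$. Both inequalities follow.

Next, we follow $\rk(a,m)$ through the motion. A flip that is not matched does not change $\Lambda$. A matched flip with $|B|=b$ changes $\theta$ exactly on the cells $C\cup Q_J$ with $\ell\leq|J|\leq\ell+K-b$. Their number is
\[ M_b=\sum_{i=0}^{K-b}\binom{2\ell}{\ell+i}. \]
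In characteristic two, the form after the flip is obtained from the form before it, and vice versa, as in Lemma~\ref{update}. The maps $\phi$ and $\psi$ are the evaluations at these $M_b$ cells. In particular, the rank changes by at most $M_b$. Call $W\subset[n]$
\begin{align*}
    &\textit{left-small} && \text{if}\quad |W|\leq a-K &&\text{and}\quad |W\cap X|\leq a-m-K;\\
    &\textit{right-small} && \text{if}\quad |W|\leq n-r-1-a &&\text{and}\quad |W\cap X|\leq|X|-r-1-(a-m).
\end{align*}

\begin{claim}\label{jump}
At a matched flip with $|B|=b$, the value of $\rk(a,m)$
\begin{enumerate}
    \item increases by $M_b$ if $W_S$ is both left-small and right-small;
    \item decreases by $M_b$ if $W_T$ is both left-small and right-small;
    \item does not change if both $W_S$ and $W_T$ are right-small.
\end{enumerate}
\end{claim}

Let $W$ be $W_S$ or $W_T$, and consider the moment at which it is blocking by Claim~\ref{sides}. Let $J$ and $J'$ range over the subsets of $[2\ell]$ with between $\ell$ and $\ell+K-b$ elements.

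Suppose $W$ is right-small. Multiplying $L_W\prod_{i\notin J}L_{y_i}$ by a suitable power of $z_0$ gives an element $G_J\in\mathcal{W}(a,m)$, since at most $|W\cap X|$ of its factors involve variables that are not blue. By Claim~\ref{block}, $G_J$ lies in the right kernel. Since $W\cap C=\emptyset$, its value at the cell $C\cup Q_{J'}$ is nonzero exactly when $J'\subset J$. These values form an invertible triangular matrix, so $\psi$ maps the right kernel onto $\FF^{M_b}$.

Suppose $W$ is left-small. Multiplying $L_WL_{x(J)}$ by a suitable power of $z_0$ gives an element $F_J\in\mathcal{U}(a,m)$. It lies in the left kernel by Claim~\ref{block}, and its value at $C\cup Q_{J'}$ is nonzero exactly when $J\subset J'$. So $\phi$ maps the left kernel onto $\FF^{M_b}$.

We now apply Lemma~\ref{update}, forwards in time for $W_S$ and backwards in time for $W_T$. This gives the first two assertions. In the third case, it gives inequalities in both directions.

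\subsection{Completing the proof}

Fix $K$ and $\rho$ as in Claim~\ref{monotone}. It suffices to prove $\Gamma(\kappa)\leq\Gamma(\kappa')$ for regular $\kappa<\kappa'$ that are close enough for some $\lambda$ to satisfy
\begin{equation}\label{window}
    \rho(1-2\kappa)<\lambda<(1-\rho)(1-2\kappa').
\end{equation}
Indeed, since $\rho<1/2$, any two regular values are joined by a finite increasing chain of such pairs. We set $\ell=\lfloor\lambda n\rfloor$, and color each element of $[n]$ blue independently with probability $\rho$. For $\tau\in\{\kappa,\kappa'\}$, put
\[ a_\tau=\lfloor(\rho+(1-2\rho)\tau)n\rfloor \quad\text{and}\quad m_\tau=\lfloor\rho(1-\tau)n\rfloor, \]
so that $a_\tau-m_\tau=(1-\rho)\tau n+O(1)$. Let $\rk_\tau$ be the value of $\rk(a_\tau,m_\tau)$ at the end of the motion. We claim that
\begin{equation}\label{expectation}
    \mathbb{E}[\rk_\tau]=\big(\Gamma(\tau)+o(1)\big)\binom{2\ell}{\ell}n^r.
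\end{equation}

To see this, fix a flip with $|B|=b\leq K$. It is matched with probability $\rho^b(1-\rho)^{r-b}$. By Chebyshev's inequality, with probability $1-O(n^{-1/3})$, both $U=S$ and $U=T$ satisfy $\big||U\cap Y|-\rho|U|\big|\leq n^{2/3}$. In that event,
\[ |W_U|=\rho n+(1-2\rho)|U|+O(n^{2/3}), \qquad |W_U\cap X|=(1-\rho)|U|+O(n^{2/3}), \]
and $|X|=(1-\rho)n+O(n^{2/3})$. So for large $n$, the set $W_U$ is left-small if $|U|\leq\tau n-n^{3/4}$, and it is right-small if $|U|\leq(1-\tau)n-n^{3/4}$. Recall that $|S|+|T|=n-r$ and $\tau<1/2$. Thus, unless $\min(|S|,|T|)$ is within $n^{3/4}$ of $\tau n$, Claim~\ref{jump} shows that the flip, if matched, changes the rank by exactly
\[ M_b\big([\,|S|\leq\tau n\,]-[\,|T|\leq\tau n\,]\big). \]
Since $\tau$ is regular, only $o(n^r)$ of the flips with $|B|\leq K$ have $\min(|S|,|T|)$ within $n^{3/4}$ of $\tau n$. In every case the change is at most $M_b$ in absolute value, and $M_b=(K+1-b+o(1))\binom{2\ell}{\ell}$. The initial rank is zero, so summing over the at most $n^r$ flips gives \eqref{expectation}.

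With probability $1-o(1)$, we have $\big||Y|-\rho n\big|\leq n^{2/3}$. For large $n$, \eqref{window} then gives
\[ 2m_\kappa\leq|Y|+\ell-K \quad\text{and}\quad 2(a_{\kappa'}-m_{\kappa'})\leq|X|-\ell+K-r-2. \]
We can pass from $(a_\kappa,m_\kappa)$ to $(a_{\kappa'},m_{\kappa'})$ by unit steps that increase $a$ or decrease $m$. Along the way, $m\leq m_\kappa$ and $a-m\leq a_{\kappa'}-m_{\kappa'}$. So Claim~\ref{step} applies at every step, and $\rk_\kappa\leq\rk_{\kappa'}$. For the remaining colorings, we use the bound $\rk_\kappa\leq M_0n^r=O\big(\binom{2\ell}{\ell}n^r\big)$. Taking expectations and using \eqref{expectation}, we get $\Gamma(\kappa)\leq\Gamma(\kappa')$. This proves Claim~\ref{monotone}, and with it Theorem~\ref{main}.

\subsection{Faces of other dimensions}

Finally, we prove Corollary~\ref{faces}. Choose a generic great sphere as an equator, and let $V'$ be the arrangement induced on it. Identify each of the two open hemispheres with $\mathbb{R}^d$ by central projection, and fix a generic linear function on each.

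Take a vertex and $s$ of the $d$ great spheres through it. Exactly one face lies on precisely these $s$ spheres and has the vertex as the lowest point of its closure in that hemisphere. The level of this face exceeds the level of the vertex by an amount between $0$ and $d$. A face that misses the equator arises exactly once in this way. A face that meets the equator arises at most twice, and such faces correspond to the faces of $V'$. Hence, for $k\geq d$,
\[ \binom ds N_{k-d}(V)-f_{s,\leq k}(V')\;\leq\; f_{s,\leq k}(V)\;\leq\;\binom ds N_k(V)+f_{s,\leq k}(V'). \]
By the right inequality, Theorem~\ref{main}, and induction on the dimension,
\[ f_{s,\leq k}(V')=O_d\big(n^{\lfloor(d-1)/2\rfloor}k^{\lceil(d-1)/2\rceil}\big). \]
On the other hand, \eqref{cyclic} shows that $N_k(\Cyc_n)$ has order $n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil}$, and that $N_{k-d}(\Cyc_n)=(1-O_d(1/k))N_k(\Cyc_n)$. So the terms coming from the equator are $O_d(N_k(\Cyc_n)/k)$. The left inequality for $\Cyc_n$, the right inequality for $V$, and Theorem~\ref{main} together give the corollary.

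\end{document}
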